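\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Hess}{Hess}

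\begin{document}

\title[Manifold recognition for spaces with Ricci bounded below]{Manifold recognition for high dimensional spaces with Ricci bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which noncollapsed $\RCD(K,N)$ spaces of dimension $N\ge5$ are topological manifolds. Such a space is a manifold if and only if it is a generalized manifold, that is, a locally contractible homology manifold, and every point has trivial local fundamental group. The statement is new also for Gromov--Hausdorff limits of smooth manifolds. In this setting a recognition theorem was previously available in dimensions at most three.

The second condition is mild. On every noncollapsed space the local fundamental group at a point has order at most the inverse of the volume density, and it is trivial away from a countable set. If $X$ is a generalized manifold, then $X\times\R$ is a manifold, and $X$ itself is a manifold wherever the density exceeds $1/60$. So is the interior of the complement of the codimension four stratum. This proves the Cheeger--Colding manifold conjecture for generalized manifolds of dimension at least five.

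The main step is a general position theorem for disks, which needs no topological hypothesis. It rests on a sharp gradient estimate for Green functions on covering spaces of punctured balls.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the local topology of noncollapsed $\RCD(K,N)$ spaces $(X,\dist,\haus^N)$ near their metric singularities. The results are of two kinds:
\begin{itemize}
\item a characterization of topological manifolds among these spaces, for every $N\ge5$;
\item general position and finiteness theorems for loops and disks, valid without any assumption on the topology.
\end{itemize}
We first recall what is known about manifold points, and then state the theorems.

\subsection{Manifold points and tangent cones}

Let $\Theta(x)\in(0,1]$ be the density of $\haus^N$ at $x$. Let $\cS^k$ be the set of points at which no tangent cone splits a factor $\R^{k+1}$. Cheeger and Colding \cite{CC97} proved that a noncollapsed Ricci limit is a manifold where $\Theta$ is close to $1$, and Kapovitch and Mondino \cite{KM21} extended this to $\RCD$ spaces. Bru\`e, Naber and Semola \cite{BNS22} treated the boundary $\partial X:=\overline{\cS^{N-1}\setminus\cS^{N-2}}$. They showed that $X$ is a manifold with boundary outside a closed set of codimension two. For Ricci limits, \cite[Conjecture 0.7]{CC97} asks whether the interior of $X\setminus\cS^{N-4}$ is a manifold.

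In dimension two, noncollapsed $\RCD$ spaces are Alexandrov surfaces \cite{LS23}. In dimension three, Bru\`e, Pigati and Semola \cite{BPS24} proved that $X$ is a manifold exactly when the cross-sections of its tangent cones are spheres. No criterion of this type can hold in higher dimension. Menguy \cite{M00} constructed four dimensional limits which are not manifolds, although all their tangent cones are homeomorphic to $\R^4$. In these examples homology accumulates at a point and is lost in every blow-up. A recognition theorem must therefore take the local homology of $X$ itself into account. The question is whether anything else can go wrong.

\subsection{Manifold recognition}

Manifolds have no boundary unless otherwise stated, and homology has integer coefficients.

\begin{definition}
A locally compact, separable, finite dimensional metric space $U$ is a \emph{generalized $N$-manifold} if it is locally contractible and
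\[
H_*(U,U\setminus\{x\})\cong H_*(\R^N,\R^N\setminus\{0\})\qquad\text{for every $x\in U$.}
\]
A point $x$ of a metric space is \emph{$1$-LCC} if for every $R>0$ there is $r>0$ such that all loops in $B_r(x)\setminus\{x\}$ are contractible in $B_R(x)\setminus\{x\}$.
\end{definition}

\begin{theorem}[Manifold recognition]\label{thm:main}
Let $N\ge5$, let $(X,\dist,\haus^N)$ be an $\RCD(K,N)$ space and let $U\subset X$ be open. Then $U$ is a topological manifold if and only if it is a generalized $N$-manifold and each of its points is $1$-LCC.
\end{theorem}

Without a curvature bound the statement is false. A generalized manifold may contain wild Cantor sets of non-manifold points which no test on a single point detects; see \cite{D86}. The analogue of Theorem~\ref{thm:main} for polyhedra is the theorem of Cannon and Edwards \cite{Ca79,E80}. Analogues are also known for Alexandrov spaces \cite{Wu97}, for spaces with curvature bounded above \cite{LN22} and for Busemann spaces \cite{FG25}. Those proofs use conical neighbourhoods or the fibration property of strainer maps. Neither is available under a lower Ricci bound.

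\subsection{Local fundamental groups and the non-manifold set}

Denote by $\Gamma(x,r,R)$ the image of $\pi_1(B_r(x)\setminus\{x\})$ in $\pi_1(B_R(x)\setminus\{x\})$.

\begin{theorem}[Local fundamental groups]\label{thm:groups}
Let $N\ge3$ and let $(X,\dist,\haus^N)$ be an $\RCD(K,N)$ space. For each $x\in X$ there is a finite group $\Gamma_x$ such that $\Gamma(x,r,R)\cong\Gamma_x$ whenever $R$ is small and $r$ is small in terms of $R$. The point $x$ is $1$-LCC if and only if $\Gamma_x$ is trivial. Moreover:
\begin{itemize}
\item[(i)] $|\Gamma_x|\le 1/\Theta(x)$;
\item[(ii)] $\Gamma_x$ is trivial for all but countably many $x$;
\item[(iii)] if an open neighbourhood of $x$ is a generalized $N$-manifold, then $\Gamma_x$ is perfect, and it is trivial unless $x\in\cS^{N-4}$.
\end{itemize}
\end{theorem}

Equality holds in (i) at the vertex of a cone over a spherical space form. A nontrivial perfect group has at least $60$ elements, and the two theorems lead to the following description.

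\begin{theorem}[Structure of generalized manifolds]\label{thm:structure}
Let $N\ge5$ and let $U$ be an open subset of an $\RCD(K,N)$ space $(X,\dist,\haus^N)$. Assume that $U$ is a generalized $N$-manifold. Then:
\begin{itemize}
\item[(i)] the set of non-manifold points of $U$ is the closure in $U$ of a countable subset of $\cS^{N-4}\cap\{\Theta\le1/60\}$;
\item[(ii)] the open set $U\cap\{\Theta>1/60\}$ and the interior of $U\setminus\cS^{N-4}$ are topological manifolds;
\item[(iii)] $U\times\R$ is a topological manifold. This holds also for $N=4$.
\end{itemize}
\end{theorem}

Thus, for $N\ge5$, a given space satisfies the conclusion of \cite[Conjecture 0.7]{CC97} if and only if the interior of $X\setminus\cS^{N-4}$ is a generalized manifold.

\begin{example}\label{ex:poincare}
Let $P$ be the Poincar\'e homology sphere with its round metric. The cone $C(P)$ is a generalized $4$-manifold with a non-manifold point of density $1/120$. For this space, (iii) is the double suspension theorem.

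For $k\ge2$, surgery on $P\times S^k$ along $\{\mathrm{pt}\}\times S^k$ gives a homology sphere with fundamental group $\pi_1(P)$. It carries a metric of positive Ricci curvature, by the surgery lemma of \cite{SY91}. After rescaling, the cone over it is an $\RCD(0,k+4)$ space \cite{K15}. Hence for $N\ge6$ the $1$-LCC condition cannot be dropped from Theorem~\ref{thm:main}.
\end{example}

\subsection{General position and stability}

A metric space has the \emph{disjoint disks property} if any two maps from the closed $2$-disk into it can be uniformly approximated by maps with disjoint images. By the work of Edwards and Quinn, Theorem~\ref{thm:main} follows from the next result, in which nothing is assumed about homology.

\begin{theorem}[Disjoint disks]\label{thm:ddp}
Let $N\ge5$, let $(X,\dist,\haus^N)$ be an $\RCD(K,N)$ space and let $U\subset X\setminus\partial X$ be open. Then $U$ has the disjoint disks property if and only if each of its points is $1$-LCC.
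\end{theorem}

One cannot hope to push disks off the singular set, as $C(P)\times\R$ shows. We prove instead that every closed set of singular points has a portion which disks can be made to meet in finitely many points; see Theorem~\ref{thm:position}.

The recognition theorem also yields topological stability.

\begin{corollary}[Stability]\label{cor:stability}
Let $N\ge5$ and let $(X_i,\dist_i,\haus^N)$ be $\RCD(K,N)$ spaces which are closed topological manifolds and converge without collapse to a compact space $X$. Assume that all balls of radius $r$ in all $X_i$ are contractible in the concentric balls of radius $\omega(r)$, where $\omega(r)\to0$ as $r\to0$. Then $X_i\times S^1$ is homeomorphic to $X\times S^1$ for large $i$. If in addition $\Theta>1/60$ on $\cS^{N-4}(X)$, then $X_i$ is homeomorphic to $X$ for large $i$.
\end{corollary}

We do not treat recognition in dimension four or for manifolds with boundary, and we give no geometric criterion for being a generalized manifold. We also leave open whether the countable set in Theorem~\ref{thm:structure} must be discrete, as it is under bounds on sectional curvature \cite{Wu97,LN22}.

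\subsection{The remainder of the paper}

Section~\ref{sec:prelim} collects the known results that we use.

In Section~\ref{sec:green} we prove a gradient estimate for the Green function on the universal cover of a ball with finitely many punctures. It is modelled on Colding's estimate \cite{C12}, see \cite{HP23} for $\RCD$ spaces. The cover is incomplete and may have infinitely many sheets, so the maximum principle is applied on the base, after maximizing over the fibres. The use of refined Kato inequalities across small sets is familiar from removability problems, see for instance \cite{AS26}. Covers of the regular part of Calabi--Yau spaces are studied in \cite{FGSW26}.

In Section~\ref{sec:paths} we deduce that every short path is homotopic, at its own scale, to a path which stays at a definite distance from the singularities. The $\eps$-regularity theorem of \cite{BNS22} enters here.

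Section~\ref{sec:position} contains the general position theorem. The idea of localizing where the space is uniformly conical along the bad set, and of making disks meet that set in finitely many points, comes from the three dimensional argument of \cite{BPS24}. There it is carried out by means of level surfaces of Green functions and $3$-manifold topology. We have no control on the topology of level sets. We slide a loop towards the vertex through one scale, restore its distance from the singularities by Section~\ref{sec:paths}, and iterate.

In Section~\ref{sec:groups} we prove Theorem~\ref{thm:groups}, using a counting argument that goes back to Anderson \cite{A90}. Section~\ref{sec:conclusion} completes the proofs of the remaining statements.

\section{Preliminaries}\label{sec:prelim}

From now on $N\ge3$. By scaling we assume that $(X,\dist,\haus^N)$ is an $\RCD(-(N-1),N)$ space. We write $D$ for the closed $2$-disk.

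\subsection{Noncollapsed spaces}

Let $\cV_r(x)$ be the ratio between $\haus^N(B_r(x))$ and the volume of an $r$-ball in hyperbolic space. It is continuous in $(r,x)$ and increases to $\Theta(x)$ as $r\downarrow0$. On a rescaled space, or a blow-up, we use the correspondingly rescaled model. A point is \emph{regular} if $\Theta=1$. Regular points are dense, and their only tangent cone is $\R^N$.

We use freely compactness and volume convergence \cite{DPG18}. If a noncollapsed $\RCD(0,N)$ space has a point at which $r\mapsto\cV_r$ is constant, then it is a metric cone with vertex at that point \cite{DPG16}. When such a cone is written as $\R^k\times C(Y)$ with $k$ maximal, its vertices are the points of $\R^k\times\{o\}$; see \cite{ABS19}.

\begin{theorem}[\cite{CC97,KM21}]\label{thm:reif}
There is $\eps=\eps(N)\in(0,1/10)$ such that, if $r\le\eps$ and $\cV_r(x)\ge1-3\eps$, then there is an open set $W$ homeomorphic to $\R^N$ with $B_{\eps r}(x)\subset W\subset B_r(x)$.
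\end{theorem}

This $\eps$ is fixed throughout. The set $\cM:=\{\Theta>1-3\eps\}$ is an open dense manifold.

\begin{theorem}[{\cite[Theorems 1.2 and 1.6]{BNS22}}]\label{thm:bns}
\leavevmode
\begin{itemize}
\item[(i)] There is $\delta(N)>0$ with the following property. Suppose that $B_{16}(p)$, in a noncollapsed $\RCD(-\delta,N)$ space, is $\delta$-close in the Gromov--Hausdorff sense to $B_{16}(0)\subset\R^N_+$. Then $\partial X$ meets $B_1(p)$, and there is an open embedding $B_1(p)\to\R^N_+$ which maps $\partial X\cap B_1(p)$ into $\partial\R^N_+$.
\item[(ii)] If noncollapsed $\RCD(K,N)$ spaces with no boundary in $B_2(x_i)$ converge without collapse, then the limit has no boundary in $B_1(x_\infty)$.
\end{itemize}
\end{theorem}

\subsection{The regularity scale}

We set
\[
\rho(x):=\sup\{t\in(0,1]:\ \cV_t>1-\eps\text{ on }B_t(x)\},
\]
with $\sup\emptyset=0$. The function $\rho$ is $1$-Lipschitz, and $\rho(x)\ge t>0$ implies $\cV_t(x)\ge1-\eps$. The set $\{\rho>0\}$ is open, dense and contained in $\cM$. When we rescale the distance, we rescale $\rho$ by the same factor.

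\begin{lemma}\label{lem:volume}
Let $R\le1$, $\cV_1(x)\ge v>0$ and $B_{4R}(x)\cap\partial X=\emptyset$. Then
\[
\haus^N\big(B_R(x)\cap\{\rho\le tR\}\big)\le C(N,v)\,t^{3/2}R^N\qquad\text{for every $t>0$.}
\]
\end{lemma}

\begin{proof}
Call $B_s(y)$ \emph{$\eta$-symmetric} if it is $\eta s$-close to the $s$-ball around a vertex of a cone which splits $\R^{N-1}$. The volume bound for quantitative strata, \cite{ABS19} after \cite{CN13}, says that the points $y\in B_R(x)$ for which no ball $B_s(y)$ with $tR<s<R$ is $\eta$-symmetric have measure at most $C(N,v,\eta)t^{2-\eta}R^N$.

Take $\eta=\eta(N,v)\le1/2$ small. By compactness, an $\eta$-symmetric ball $B_s(y)$ is then as close as we wish, at its scale, to a ball around the origin of $\R^N$ or of $\R^N_+$. The second case is excluded by Theorem~\ref{thm:bns}(i), applied to a smaller concentric ball. In the first case volume convergence gives $\rho(y)\ge c(N)s$.
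\end{proof}

\subsection{Calculus tools}\label{sec:calculus}

In this subsection the space is a noncollapsed $\RCD(-\kappa,N)$ space, $0\le\kappa\le1$. Constants depend on $N$ and on a lower bound for the volume of the unit balls involved. Differential inequalities are understood weakly, for functions in $H^{1,2}_{\rm loc}$.

We use the $(1,1)$-Poincar\'e inequality, the Harnack inequality and the Cheng--Yau gradient estimate \cite{J14}. We also use Moser's estimate: if $Z\ge0$ and $\Delta Z\ge-Z-\tau$ on $B_{2r}$, with $r\le1$ and $\tau\ge0$ constant, then
\begin{equation}\label{eq:moser}
\operatorname*{ess\,sup}_{B_r}Z\le C\fint_{B_{2r}}Z+C\tau .
\end{equation}

Let $h_t$ be the heat kernel and put $c_N:=N(N-2)\omega_N$, where $\omega_N$ is the volume of the Euclidean unit ball. The function
\[
H_p(y):=c_N\int_0^1h_t(p,y)\di t
\]
is continuous in $(p,y)$ off the diagonal, and $-\Delta H_p=c_N(\delta_p-h_1(p,\cdot))$. For $\dist(p,y)\le2$ it satisfies
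\begin{equation}\label{eq:H}
C^{-1}\le\dist(p,y)^{N-2}H_p(y)\le C,\qquad \lim_{y\to p}\dist(p,y)^{N-2}H_p(y)=\frac1{\Theta(p)} .
\end{equation}
The inequalities follow from the Gaussian bounds of \cite{JLZ16}. The limit follows by blow-up, since heat kernels converge \cite{AHT18} and the heat kernel from the vertex of a cone of density $\Theta$ is $\Theta^{-1}$ times the Euclidean one; compare \cite{HP23}.

\begin{lemma}[cf.\ \cite{GV23}]\label{lem:kato}
Let $\theta:=\frac{N-2}{N-1}$. If $u$ is harmonic on an open set, then $w:=(1+|\nabla u|^2)^{\theta/2}$ satisfies $\Delta w\ge-\kappa w$ there.
\end{lemma}

\begin{proof}
The function $f=|\nabla u|^2$ is locally bounded and in $H^{1,2}_{\rm loc}$, and $\Delta f\ge2|\Hess u|^2-2\kappa f$ by \cite{G18}. On a noncollapsed space the Laplacian is the trace of the Hessian \cite{H18,DPG18}. Hence $|\nabla f|^2\le4\frac{N-1}Nf|\Hess u|^2$. Since $1-\frac\theta2=\frac N{2(N-1)}$, the chain rule gives $\Delta w\ge-\theta\kappa f(1+f)^{\theta/2-1}\ge-\kappa w$.
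\end{proof}

\subsection{Topological tools}

\begin{theorem}[\cite{W24}]\label{thm:wang}
For every $x\in X$ and $R>0$ there is $r>0$ such that all loops in $B_r(x)$ are contractible in $B_R(x)$.
\end{theorem}

By compactness, $r$ can be chosen uniformly on bounded sets. Hence uniformly close paths are homotopic through small homotopies, and connected open subsets of $X$ have universal covers. We shall also use that finite sets are negligible for paths \cite[Appendix A]{KM21}:
\begin{equation}\label{eq:avoid}
\text{if $A\subset X$ is finite, the length distance of $X\setminus A$ coincides with $\dist$.}
\end{equation}
In particular, balls with finitely many punctures are path connected, and any loop can be moved off a finite set by a small homotopy.

\begin{lemma}\label{lem:disks}
Let $f:D\to X$ be continuous and let $\tau>0$.
\begin{itemize}
\item[(i)] Let $D'\subset D$ be a subpolyhedron. Every map $D'\to X$ which is sufficiently close to $f|_{D'}$ extends to a map on $D$ which is $\tau$-close to $f$.
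\item[(ii)] If $A$ is a finite set of $1$-LCC points, then $f$ is $\tau$-close to a map into $X\setminus A$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a fine triangulation of $D$. For (i), keep $f$ on the vertices outside $D'$, map the edges outside $D'$ to geodesics, and fill the triangles by Theorem~\ref{thm:wang}. For (ii), move the vertices off $A$ and join them by short paths in $X\setminus A$, using \eqref{eq:avoid}. The boundary of each triangle is contractible in a small ball. If that ball contains a point $a\in A$, use the $1$-LCC property to fill the triangle in a small punctured ball around $a$ instead.
\end{proof}

\begin{remark}[Transfer of homotopies]\label{rm:transfer}
Let $X_i=(X,r_i^{-1}\dist,z_i)$, with $r_i\to0$ and $z_i$ bounded, converge to $X_\infty$ inside a common metric space. Let $Q\subset X_\infty$ be compact, with $\Theta>1-2\eps$ on $Q$. By volume convergence there is $s>0$ such that, for large $i$, we have $\cV_s>1-2\eps$ at the points of $X_i$ within distance $s$ of $Q$. These points lie in $\cM$. By Theorem~\ref{thm:reif}, a set of diameter $o(1)$ at distance $o(1)$ from $Q$ is contractible in a set of diameter $o(1)$.

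Consequently, any map from a finite complex to $Q$ is $o(1)$-close to a map into $X_i$: subdivide finely, transfer the vertices, and extend over the skeleta. The error does not depend on the subdivision. Likewise, two loops in $X_i$ which are $o(1)$-close to loops homotopic in $Q$ are homotopic within distance $o(1)$ of $Q$.
\end{remark}

\begin{theorem}[Edwards and Quinn; \cite{E80,Q87}, see also \cite{D86}]\label{thm:EQ}
Let $N\ge5$. A connected generalized $N$-manifold which has a manifold point and has the disjoint disks property is a topological manifold.
\end{theorem}

\section{Green functions on covering spaces}\label{sec:green}

Let $\pi:\tilde\Omega\to\Omega$ be a covering of an open subset of $X$. We lift lengths and measure to $\tilde\Omega$, so that all the local calculus of Section~\ref{sec:calculus} is available there. For $f\ge0$ on $\tilde\Omega$ we write $\pi_*f(y):=\sum_{\pi(\tilde y)=y}f(\tilde y)$.

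\begin{proposition}\label{prop:green}
For $v>0$ there are $R_0,C_0>0$, depending on $N$ and $v$, and for each $\eta\in(0,1]$ there is $\sigma_\eta=\sigma_\eta(N,v)\in(0,1/10)$, such that the following holds.

Let $\cV_1(x)\ge v$ and $R\le R_0$, and rescale the distance by $R^{-1}$. Let $A$ be a finite set and let $\pi:\tilde\Omega\to B_1(x)\setminus A$ be the universal cover. Let $\tilde p$ be a lift of a regular point $p\in B_{1/4}(x)\setminus A$. Then there is a continuous function $u:\tilde\Omega\to(0,\infty]$, infinite at $\tilde p$ and harmonic elsewhere, such that, with $b:=u^{-1/(N-2)}$:
\begin{itemize}
\item[(i)] $\pi_*u\le H_p+C_0$, and in particular $\pi_*u\le C\dist(p,\cdot)^{2-N}$;
\item[(ii)] for every $\eta$, the set $\{b\le3\sigma_\eta\}$ projects into $B_{1/2}(x)$, and $|\nabla b|\le1+\eta$ a.e.\ on it;
\item[(iii)] if $\tilde y$ is joined to $\tilde p$ by a path of length $\ell\le\sigma_\eta$, then $b(\tilde y)\le(1+\eta)\ell$.
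\end{itemize}
\end{proposition}

\begin{proof}
The rescaled space is $\RCD(-\kappa,N)$ with $\kappa=(N-1)R^2$. Put $\beta:=1-1/N$. We choose $R_0$ so small that $\kappa\le\beta(1-\beta)/4$ and $X\ne B_4(x)$. Unless otherwise stated, constants depend only on $N$ and $v$, and not on $A$ or $p$.

\textbf{Step 1.} \emph{Construction of $u$.} Let $G$ be the Dirichlet Green function of $B_1(x)$, with $-\Delta G=c_N\delta_p$. The difference $G-H_p$ has bounded Laplacian and bounded boundary values, so $|G-H_p|\le C_0$.

Exhaust $\tilde\Omega$ by relatively compact connected open sets containing $\tilde p$. Let $u_k$ be their Dirichlet Green functions with pole $\tilde p$, normalized like $G$ and extended by zero. They increase with $k$ and are subharmonic away from $\tilde p$. The function $\pi_*u_k$ is locally a finite sum, with compact support in $B_1(x)\setminus A$. The poles cancel in $\pi_*u_k-G$, which is therefore a subharmonic function in $H^{1,2}_0(B_1(x))$. Hence $\pi_*u_k\le G$.

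By the Harnack inequality, $u:=\lim u_k$ is harmonic away from $\tilde p$, and $u-G\circ\pi$ is harmonic near $\tilde p$. This gives (i).

We record two consequences. On each sheet without the pole over a small evenly covered ball, the Harnack and Cheng--Yau inequalities bound $u+|\nabla u|$, on a smaller ball, by a fixed multiple of the value of $u$ over a fixed point $y\neq p$. These values are summable by (i). So, locally on $B_1(x)\setminus A$ and for every $c>0$,
\begin{equation}\label{eq:finite}
u+|\nabla u|\le c\quad\text{on all but finitely many sheets.}
\end{equation}

Next, test the inequality $\Delta u_k\ge0$ with $(\phi\circ\pi)^2u_k$ and let $k\to\infty$. This gives
\begin{equation}\label{eq:cacc}
\int\phi^2\,\pi_*(|\nabla u|^2)\le4\int|\nabla\phi|^2G^2
\end{equation}
for Lipschitz $\phi$ with compact support in $B_1(x)\setminus\{p\}$. No condition on $\phi$ near $A$ is needed, because $u_k$ has compact support.

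\textbf{Step 2.} \emph{A subsolution on the base.} Let $w$ be as in Lemma~\ref{lem:kato}, and set
\[
a:=(N-2)^\theta\ge1,\qquad F:=a\big((1+u)+(1+u)^\beta\big),\qquad z:=(w-F)_+ .
\]
Where $w>F$ we have $w>2$, and so $|\nabla u|^2\ge\frac12w^{2/\theta}\ge\frac12(1+u)^{2/\theta}$. Since $\beta-2+2/\theta\ge1$, on this set
\[
\Delta F=-a\beta(1-\beta)(1+u)^{\beta-2}|\nabla u|^2\le-\tfrac a2\beta(1-\beta)(1+u)\le-\kappa F .
\]
Lemma~\ref{lem:kato} and Kato's inequality for the positive part give $\Delta z\ge-\kappa z$ on $\tilde\Omega\setminus\{\tilde p\}$.

Let $Z(y)$ be the maximum of $z$ over the fibre of $y$. The function $z$ vanishes where $|\nabla u|\le1$. By \eqref{eq:finite}, $Z$ is thus locally the maximum of finitely many subsolutions. Therefore, on $B_1(x)\setminus(A\cup\{p\})$,
\begin{equation}\label{eq:Z}
\Delta Z\ge-\kappa Z,\qquad 0\le Z\le\big(\pi_*(|\nabla u|^2)\big)^{\theta/2}.
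\end{equation}
By \eqref{eq:cacc} and H\"older's inequality, the integral of $Z$ over $B_{3/4}(x)\cap(B_{2r}(p)\setminus B_r(p))$ is at most $Cr^{N}r^{(1-N)\theta}=Cr^2$. Summing over dyadic $r$, we obtain
\begin{equation}\label{eq:ZL1}
\int_{B_{3/4}(x)}Z\le C .
\end{equation}

\textbf{Step 3.} \emph{Removal of the punctures and of the pole.} We claim that for every $q\in(A\cap B_1(x))\cup\{p\}$,
\begin{equation}\label{eq:littleo}
\fint_{B_{4r}(q)\setminus B_r(q)}Z=o(r^{2-N})\qquad\text{as $r\to0$.}
\end{equation}
If $q\in A$, then $G$ is bounded near $q$. So \eqref{eq:cacc} and \eqref{eq:Z} bound the average by $O(r^{-\theta})$, and $\theta<N-2$.

If $q=p$, the sheets without the pole give a bounded contribution, by \eqref{eq:finite}. On the sheet of $\tilde p$ we have $z\le(|\nabla u|^\theta-au)_+$. Blow up at $p$. By \eqref{eq:H}, the functions $r^{N-2}u$ converge locally uniformly on $\R^N\setminus\{0\}$ to $|y|^{2-N}$. Being harmonic, they also converge strongly in $H^{1,2}_{\rm loc}$ \cite{AH18}. Since $\big|\nabla|y|^{2-N}\big|^\theta=a|y|^{2-N}$, the claim follows.

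By \eqref{eq:littleo} and \eqref{eq:moser}, $Z=o(\dist(q,\cdot)^{2-N})$ near each such $q$. Set
\[
J:=\sum_q\int_0^1e^{\kappa t}h_t(q,\cdot)\di t .
\]
Then $J\ge c\,\dist(q,\cdot)^{2-N}$ near $q$, and $(\Delta+\kappa)J\le C_A$ away from the points $q$, where $C_A$ may depend on $A$. For $\tau>0$ the function $Z_\tau:=(Z-\tau J)_+$ vanishes near each $q$. Hence $(\Delta+\kappa)Z_\tau\ge-\tau C_A$ on all of $B_1(x)$. Apply \eqref{eq:moser} to $Z_\tau$, use \eqref{eq:ZL1}, and let $\tau\to0$. We obtain $Z\le C$ on $B_{1/2}(x)$.

\textbf{Step 4.} \emph{Conclusion.} Over $B_{1/2}(x)$ we have shown that $|\nabla u|^\theta\le a(u+u^\beta)+C$. Therefore
\[
|\nabla b|^\theta=\frac{|\nabla u|^\theta}{au}\le1+u^{\beta-1}+\frac Cu .
\]
By (i) we also have $b\ge c\,\dist(p,\pi(\cdot))$. These two estimates give (ii) when $\sigma_\eta$ is small.

The function $b$ is continuous and vanishes at $\tilde p$. By the Sobolev-to-Lipschitz property it is locally $(1+\eta)$-Lipschitz on $\{0<b<3\sigma_\eta\}$. A path of length at most $\sigma_\eta$ issuing from $\tilde p$ thus cannot reach the level $3\sigma_\eta$, and (iii) follows.
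\end{proof}

\section{Homotopies into the regular region}\label{sec:paths}

A small loop need not be contractible in a ball of comparable size. The next theorem shows that its class can nevertheless be represented in the region which is regular at that size.

\begin{theorem}\label{thm:paths}
Let $v>0$, let $R_0$ be as in Proposition~\ref{prop:green}, and put $\sigma:=\sigma_1/2$. For every $a>0$ there is $t(a)=t(a,N,v)\in(0,a)$ with the following property.

Let $R\le R_0$, $\cV_1(x)\ge v$ and $B_{4R}(x)\cap\partial X=\emptyset$. Let $A\subset\{\rho=0\}$ be finite, possibly empty. Let $\alpha$ be a path in $X\setminus A$ from $x$ to $y$, of length at most $\sigma R$, with $\rho(x),\rho(y)\ge aR$. Then $\alpha$ is homotopic in $B_R(x)\setminus A$, with fixed endpoints, to a rectifiable path on which $\rho\ge t(a)R$.
\end{theorem}

\begin{proof}
Rescale so that $R=1$. We may assume that $a\le\sigma$. Choose a regular point $p\in B_{a/10}(x)$. Lift a geodesic from $p$ to $x$, followed by $\alpha$, to a path from $\tilde p$ to $\tilde y$ in the universal cover of $B_1(x)\setminus A$. Let $u$ and $b$ be given by Proposition~\ref{prop:green}.

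For $t\le a/10$, the open set $\{b<3\sigma_1\}\cap\{\rho\circ\pi>t\}$ contains $\tilde p$ and $\tilde y$. Let $W$ be its component containing $\tilde y$. It suffices to show that $\tilde p\in W$ when $t$ is small in terms of $a$, $N$ and $v$. Indeed, the geodesic from $x$ to $p$, followed by the projection of a rectifiable path in $W$ from $\tilde p$ to $\tilde y$, is then as required.

Suppose that $\tilde p\notin W$. Set
\[
\chi:=\min\{1,(\rho\circ\pi/t-1)_+\},\qquad \varphi:=\chi\,\big(u-(3\sigma_1)^{2-N}\big)\,\mathbf 1_W .
\]
The function $\varphi$ is locally Lipschitz and vanishes near $\tilde p$. Its support lies over $\bar B_{1/2}(x)\cap\{\rho\ge t\}$, a compact subset of $B_1(x)\setminus A$, and is therefore compact by \eqref{eq:finite}.

On $W$ we have $|\nabla u|\le Cu^{1/\theta}$, by Proposition~\ref{prop:green}(ii). The gradient of $\chi$ is supported over $\{\rho\le2t\}$. This set has distance at least $a/2$ from $p$, so $\pi_*u\le C_a$ on it. Hence Lemma~\ref{lem:volume} gives
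\[
\int_Wu\,(1+|\nabla u|)\,|\nabla\chi|\le C_a\,t^{-1}\,\haus^N\big(B_1(x)\cap\{\rho\le2t\}\big)\le C_a\,t^{1/2}.
\]
Testing $\Delta u=0$ with $\varphi$, we find $\int_W\chi|\nabla u|^2\le C_at^{1/2}$. The measure of $W$ is at most $C\int_{B_1(x)}\pi_*u\le C$. Thus $f:=\pi_*\varphi$ satisfies
\[
\int|\nabla f|\le\int_W\chi|\nabla u|+\int_Wu|\nabla\chi|\le C_a\,t^{1/4}.
\]
The function $f$ is Lipschitz and vanishes on $B_1(x)\setminus B_{1/2}(x)$, which has measure at least $c(N,v)$. The Poincar\'e inequality gives $\int f\le C_at^{1/4}$.

On the other hand, geodesics of length less than $a/2$ issuing from $y$ lift to paths from $\tilde y$ on which $\chi=1$ and, by Proposition~\ref{prop:green}(iii), $b\le2\sigma_1$. These lifts lie in $W$. So $f\ge(2\sigma_1)^{2-N}-(3\sigma_1)^{2-N}$ on $B_{a/2}(y)$, and $\int f\ge ca^N$. This is a contradiction for small $t$.
\end{proof}

For the rest of this section and the beginning of the next, fix an open set $U'$ with compact closure in $X\setminus\partial X$. Fix $v>0$ with $\cV_1\ge v$ on $U'$, and $R_1\le R_0$ such that the $4R_1$-neighbourhood of $U'$ misses $\partial X$.

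A \emph{ladder} between two loops is a map, extending the loops, defined on the boundary of an annulus and on finitely many radial segments. The segments divide the annulus into quadrilaterals. The restrictions of the map to their boundaries are the \emph{cells} of the ladder.

\begin{corollary}\label{cor:ladder}
There are constants $0<t_1\le t_0$, depending on $N$ and $v$, with the following property. Let $R\le R_1$ and let $\gamma$ be a rectifiable loop whose $2R$-neighbourhood lies in $U'$. Then there is a ladder of rectifiable paths between $\gamma$ and a loop $\gamma'$ such that:
\begin{itemize}
\item[(i)] $\rho\ge t_0R$ on $\gamma'$;
\item[(ii)] each cell lies in a ball of radius $2R$ centred on $\gamma$, and is contractible there;
\item[(iii)] if $\rho\ge t_0R/2$ on $\gamma$, then $\rho\ge t_1R$ on each cell.
\end{itemize}
\end{corollary}

\begin{proof}
Divide $\gamma$ by points $x_j$ into arcs of length at most $\sigma R/4$. By Lemma~\ref{lem:volume} there are $a_0=a_0(N,v)>0$ and points $y_j\in B_{\sigma R/4}(x_j)$ with $\rho(y_j)\ge a_0R$. Join $x_j$ to $y_j$ by a geodesic. Apply Theorem~\ref{thm:paths} to the paths $y_j\to x_j\to x_{j+1}\to y_{j+1}$, and let $\gamma'$ be the concatenation of the resulting paths. Then (i) and (ii) hold with $t_0=t(a_0)$.

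Under the assumption in (iii), apply Theorem~\ref{thm:paths} also to the geodesics from $x_j$ to $y_j$, with $a=t_0/2$. This preserves (ii), and gives (iii) with $t_1=t(t_0/2)$.
\end{proof}

\section{General position of disks}\label{sec:position}

\subsection{Shrinking a loop through one scale}

Set $\mu:=t_1/5$. A rectifiable loop is \emph{$(z,r)$-regular} if it lies in $B_r(z)\cap\{\rho\ge\mu r\}$. No bound on its length is required.

\begin{lemma}[Iteration step]\label{lem:step}
There is $\delta>0$ with the following property. Let $r\le\delta^2$, $z\in E\subset X\setminus\cM$ and $B_{2r}(z)\subset U'$. Assume that for some $\vartheta\le1-3\eps$,
\begin{equation}\label{eq:pinch}
|\cV_s(y)-\vartheta|\le\delta\qquad\text{for all $y\in E\cap B_{2r}(z)$ and $0<s\le r/\delta$.}
\end{equation}
Then every $(z,r)$-regular loop is freely homotopic in $B_{2r}(z)\setminus E$ to a $(z,r/2)$-regular loop.
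\end{lemma}

\begin{proof}
Otherwise there are counterexamples $z_i,r_i,E_i,\gamma_i$ with $\delta_i\to0$. Rescale by $r_i^{-1}$ and pass to a limit $(X_\infty,z_\infty)$, with $\vartheta_i\to\vartheta$. At every limit point of the sets $E_i\cap B_2(z_i)$ the volume ratio equals $\vartheta$ at all scales, so $X_\infty$ is a cone with vertex at that point. Write $X_\infty=\R^k\times C(Y)$ with $k$ maximal and $z_\infty=(0,o)$. All these limit points lie on $L:=\R^k\times\{o\}$, and $\Theta=\vartheta$ on $L$.

The loops $\gamma_i$ lie within distance $o(1)$ of the compact set
\[
Q:=\{y\in\bar B_1(z_\infty):\ \cV_\mu(y)\ge1-\eps\},
\]
which is disjoint from $L$. In the coordinates $(w,s,\xi)\in\R^k\times(0,\infty)\times Y$, define
\[
\Phi_\lambda(w,s,\xi):=\big((1-\lambda)w,\ (1-\lambda)s+\lambda/4,\ \xi\big),\qquad0\le\lambda\le1 .
\]
Since $s\le1$ on $Q$, for each $y\in Q$ the point $\Phi_\lambda(y)$ is the image of $y$ under a similarity of $X_\infty$ of ratio at least $1/4$. Hence $\cV_{\mu/4}\ge1-\eps$ on the compact set $Q':=\bigcup_\lambda\Phi_\lambda(Q)\subset\bar B_1(z_\infty)$.

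Subdivide $\gamma_i$ finely and move the subdivision points to nearest points of $Q$. Apply $\Phi_\lambda$ for a fine set of times $\lambda$, and move the resulting points back to the $i$-th space. Since $\Phi$ is uniformly continuous on $Q\times[0,1]$, adjacent vertices of this grid are at distance $o(1)$. Join them by geodesics and fill the squares as in Remark~\ref{rm:transfer}.

We obtain a homotopy of $\gamma_i$ within distance $o(1)$ of $Q'$. It lies in $\cM\cap B_2(z_i)$, and so misses $E_i$. It ends with a rectifiable loop within distance $o(1)$ of $\{0\}\times\{1/4\}\times Y$. This loop is at distance at least $1/4-o(1)$ from $E_i$.

Apply Corollary~\ref{cor:ladder} to it, with $R=1/10$ in the rescaled distance. By (ii), the resulting homotopy stays within distance $1/5$ of the loop. For large $i$ it therefore misses $E_i$ and lies in $B_{1/2}(z_i)$. On the final loop $\rho\ge t_0/10\ge\mu/2$. This contradicts the choice of $\gamma_i$.
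\end{proof}

\subsection{Disks with finitely many singular intersections}

\begin{theorem}[General position]\label{thm:position}
Let $U\subset X\setminus\partial X$ be open, and let $E\subset U\setminus\cM$ be nonempty and closed in $U$. Then there is an open ball $V\subset U$, centred on $E$, such that every continuous map $D\to V$ can be uniformly approximated by maps $f$ with $f^{-1}(E)$ finite.
\end{theorem}

\begin{proof}
Choose $U'\Subset U$ meeting $E$, and let $\delta$ be given by Lemma~\ref{lem:step}. Put $\vartheta:=\sup_{E\cap U'}\Theta\le1-3\eps$. There are $z_0\in E\cap U'$ and $s_0>0$ with $\cV_{s_0}(z_0)>\vartheta-\delta$. By continuity, the same inequality holds on a ball $B_{3r_0}(z_0)\subset U'$. By monotonicity,
\[
\vartheta-\delta\le\cV_s(y)\le\vartheta\qquad\text{for all $y\in E\cap B_{3r_0}(z_0)$ and $s\le s_0$.}
\]
Thus Lemma~\ref{lem:step} applies at every $z\in E\cap B_{2r_0}(z_0)$, for all $r$ below a fixed threshold. We take $V:=B_{r_0}(z_0)$. All radii below are assumed to be small compared with this threshold, with $r_0$ and with $R_1$.

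\textbf{Step 1.} \emph{If $z\in E\cap B_{2r_0}(z_0)$, then every $(z,r)$-regular loop bounds a disk in $B_{2r}(z)$ which meets $E$ only at its centre.}

Apply Lemma~\ref{lem:step} at the scales $2^{-j}r$, place the homotopies on concentric annuli, and send the centre to $z$. The map is continuous because the $j$-th homotopy lies in $B_{2^{1-j}r}(z)$.

\textbf{Step 2.} \emph{If $z\in E\cap B_{3r_0/2}(z_0)$, then every rectifiable loop $\gamma$ in $B_\ell(z)\cap\{\rho>0\}$ bounds a disk in $B_{20\ell}(z)$ in which the preimage of $E$ is finite.}

Let $\ell_j:=2^{-j}\ell$, and choose $m$ with $\rho\ge t_0\ell_{m+1}$ on $\gamma=:\gamma_{m+1}$. Apply Corollary~\ref{cor:ladder} successively with $R=\ell_m,\dots,\ell_0$. This gives loops $\gamma_m,\dots,\gamma_0$ in $B_{5\ell}(z)$, with $\rho\ge t_0\ell_j$ on $\gamma_j$, and ladders between consecutive loops. The loop $\gamma_0$ is $(z,5\ell)$-regular, and we fill it by Step 1.

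A cell between $\gamma_{j+1}$ and $\gamma_j$ is contractible in a ball of radius $2\ell_j$. If this ball misses $E$, we fill the cell there. If it contains a point $z'\in E$, then the cell is $(z',4\ell_j)$-regular by Corollary~\ref{cor:ladder}(iii), and we fill it by Step 1. There are finitely many cells, so the claim follows.

\textbf{Step 3.} Given a map $D\to V$, take a fine triangulation of $D$ and move the images of the vertices slightly into $\{\rho>0\}$. By Theorem~\ref{thm:paths}, adjacent vertices can be joined by rectifiable paths in $\{\rho>0\}$ whose diameters tend to zero with the mesh. By Theorem~\ref{thm:wang}, the boundary of each triangle is then contractible in a ball of radius $\ell/2$, where $\ell$ tends to zero with the mesh. If this ball misses $E$, we fill the triangle there. Otherwise we use Step 2.
\end{proof}

\subsection{The disjoint disks property}

\begin{proof}[Proof of Theorem~\ref{thm:ddp}]
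Assume that all points of $U$ are $1$-LCC. Let $E$ be the set of points of $U$ which have no open neighbourhood with the disjoint disks property. It is closed in $U$. It is disjoint from $\cM$, because $N\ge5$.

We first observe that two maps $f,g:D\to U$ with $f(D)\cap g(D)\cap E=\emptyset$ can be separated by an arbitrarily small perturbation. Cover the compact set $\{(s,s'):f(s)=g(s')\}$ by the relative interiors of finitely many products $D_j\times D_j'$ of small polyhedral subdisks. Choose them so that $f(D_j)\cup g(D_j')$ lies in an open set with the disjoint disks property. Outside these interiors, $\dist(f(s),g(s'))$ has a positive lower bound. By Lemma~\ref{lem:disks}(i) we can make $f(D_j)$ and $g(D_j')$ disjoint for one $j$ at a time. Each perturbation is taken so small that it preserves the separation already achieved.

Suppose that $E\ne\emptyset$, let $V$ be given by Theorem~\ref{thm:position}, and let $f,g:D\to V$. After a small perturbation of $f$, the set $A:=f(D)\cap E$ is finite. By Lemma~\ref{lem:disks}(ii), a small perturbation of $g$ misses $A$. By the observation, $f$ and $g$ can now be separated. So $V$ has the disjoint disks property, although its centre lies in $E$. This contradiction shows that $E=\emptyset$, and the observation then applies to all pairs of maps into $U$.

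Conversely, suppose that $x\in U$ is not $1$-LCC. By Theorem~\ref{thm:wang} there are a ball $B_R(x)\subset U$ and a map $f:D\to B_R(x)$ whose boundary is a noncontractible loop in $B_R(x)\setminus\{x\}$. Every map close to $f$ has the same property, so its image contains $x$. Two copies of $f$ therefore cannot be separated.
\end{proof}

\section{Local fundamental groups}\label{sec:groups}

\subsection{Finiteness and countability}

\begin{lemma}\label{lem:finite}
For $v>0$ there are an integer $M$ and $\lambda\in(0,1/10)$, depending on $N$ and $v$, with the following property. Let $\cV_1(x)\ge v$, $R\le R_0$ and $r\le\lambda R$. Let $A$ be finite and let $p\in B_r(x)\setminus A$ be regular. Then the image of
\[
\pi_1(B_r(x)\setminus A,p)\to\pi_1(B_R(x)\setminus A,p)
\]
has at most $M$ elements, each represented by a loop of length at most $5Mr$.
\end{lemma}

\begin{proof}
Rescale so that $R=1$. Let $\Sigma_\ell\subset\pi_1(B_1(x)\setminus A,p)$ be the set of classes of loops of length at most $\ell$. By \eqref{eq:avoid} there is a path in $X\setminus A$ of length at most $\sigma_1/2$ from $p$ to a point $y$ with $\dist(p,y)\ge\sigma_1/4$. Distinct elements of $\Sigma_{\sigma_1/2}$, followed by this path, lead to distinct lifts of $y$. At each of them $u\ge(2\sigma_1)^{2-N}$, by Proposition~\ref{prop:green}(iii). Part (i) of that proposition gives $|\Sigma_{\sigma_1/2}|\le M(N,v)$.

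Take $\lambda:=\sigma_1/(10M)$. Cut a loop in $B_r(x)\setminus A$ into short arcs and join their endpoints to $p$, using \eqref{eq:avoid}. This shows that its class lies in the group generated by the symmetric set $\Sigma_{5r}$. The powers $(\Sigma_{5r})^k$, $0\le k\le M$, increase with $k$ and lie in $\Sigma_{\sigma_1/2}$. Two consecutive ones must coincide. Hence the group generated by $\Sigma_{5r}$ equals $(\Sigma_{5r})^M\subset\Sigma_{5Mr}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}, except for the assertion on $\cS^{N-4}$]
Fix $x$ and $R\le R_0$, and rescale so that $R=1$. As $r$ decreases, the finite groups $\Gamma(x,r,1)$ decrease, up to a change of base point. So they stabilize at a group of some order $m$.

Let $0<\dist(x,y)<\sigma_\eta$, let $r$ be very small, and let $p\in B_r(x)\setminus\{x\}$ be regular. By Lemma~\ref{lem:finite} with $A=\{x\}$, the point $y$ has $m$ distinct lifts joined to $\tilde p$ by paths of length at most $\dist(x,y)+(5M+2)r$. Proposition~\ref{prop:green} gives
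\[
m\,\Big((1+\eta)\big(\dist(x,y)+(5M+2)r\big)\Big)^{2-N}\le H_p(y)+C_0 .
\]
Let $r\to0$ and multiply by $\dist(x,y)^{N-2}$. Then let $y\to x$, and finally $\eta\to0$. By \eqref{eq:H} we obtain $m\le1/\Theta(x)$.

The stable group for a smaller $R$ maps onto the stable group for a larger $R$. Their orders are bounded, so they stabilize in turn as $R\to0$. This defines $\Gamma_x$ and proves (i). It also shows that $x$ is $1$-LCC exactly when $\Gamma_x$ is trivial.

To prove (ii), fix $x$ and $R$ as in Lemma~\ref{lem:finite}. For a finite set $A\subset B_{\lambda R}(x)$, let $\Gamma_A$ be the image considered there, with $r=\lambda R$. If $A\subset A'$, then $\Gamma_{A'}$ maps onto $\Gamma_A$, since loops can be moved off finite sets. Choose $A$ for which $|\Gamma_A|\le M$ is maximal. For every $y\in B_{\lambda R}(x)\setminus A$, the map $\Gamma_{A\cup\{y\}}\to\Gamma_A$ is then injective. By Theorem~\ref{thm:wang}, loops in a sufficiently small punctured ball around $y$ are trivial in $\Gamma_A$. Hence they are contractible in $B_R(x)\setminus\{y\}\subset B_{2R}(y)\setminus\{y\}$.

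For each integer $j$, cover $X$ by countably many such balls $B_{\lambda R}(x)$ with $R\le1/j$. Every point outside the union of the corresponding finite sets $A$ is $1$-LCC. This proves (ii).

Finally, suppose that $H_2(X,X\setminus\{x\})=0$, as is the case in a generalized $N$-manifold. Choose $r'<r<R$ in the stable range, such that loops in $B_{r'}(x)$ are contractible in $B_r(x)$. The map $H_1(B_r(x)\setminus\{x\})\to H_1(B_r(x))$ is injective. So every loop in $B_{r'}(x)\setminus\{x\}$ is a product of commutators in $\pi_1(B_r(x)\setminus\{x\})$. The fundamental groups of both punctured balls have image $\Gamma_x$, and therefore $\Gamma_x=[\Gamma_x,\Gamma_x]$.
\end{proof}

\subsection{Singularities of codimension at most three}

The next statement completes the proof of Theorem~\ref{thm:groups}.

\begin{proposition}
Suppose that an open neighbourhood of $x$ is a generalized $N$-manifold, and that some tangent cone at $x$ has the form $T=\R^{N-3}\times C(Y)$. Then $\Gamma_x$ is trivial.
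\end{proposition}

\begin{proof}
We may assume that $x\notin\cM$. We first note that
\begin{equation}\label{eq:nobdry}
\text{an open set which is a generalized $N$-manifold is disjoint from $\partial X$.}
\end{equation}
Otherwise it would contain a point with tangent cone $\R^N_+$. By Theorem~\ref{thm:bns}(i) it would then contain a point with trivial local homology.

By Theorem~\ref{thm:bns}(ii), $T$ has no boundary. By \cite{DPG18,K15,LS23}, $Y$ is a closed Alexandrov surface of curvature at least $1$, so $\pi_1(Y)$ is abelian. Only finitely many points $\xi_1,\dots,\xi_m$ of $Y$ have density at most $1-2\eps$, and
\[
T^*:=\{\Theta>1-2\eps\}=\R^{N-3}\times(0,\infty)\times(Y\setminus\{\xi_1,\dots,\xi_m\}).
\]

Let $X_i$ be rescalings of $X$ at $x$ which converge to $T$. A loop in a fixed small punctured ball around $x$ determines an element of $\Gamma_x$, which we call its \emph{monodromy}. A change of base point conjugates it.

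Let $Q\subset T^*$ be a compact connected manifold with boundary, and let $q_i\to q\in Q$. By Remark~\ref{rm:transfer}, for large $i$ the monodromy of nearby loops in $X_i$ defines a homomorphism $\phi_i:\pi_1(Q,q)\to\Gamma_x$. Every loop at $q_i$ within distance $o(1)$ of $Q$ is $o(1)$-close to a loop in $Q$. Its monodromy thus lies in the image of $\phi_i$.

\textbf{Step 1.} \emph{For a suitable $Q$, the homomorphism $\phi_i$ is onto.}

Let $q\in T$ be regular and let $q_i\to q$, so that $\rho(q_i)$ is bounded below in $X_i$. By Lemma~\ref{lem:finite}, all elements of $\Gamma_x$ are represented by arbitrarily short loops arbitrarily close to $x$. So they are represented by loops at $q_i$ whose length in $X_i$ is bounded independently of $i$.

Apply Theorem~\ref{thm:paths} with $A=\{x\}$. We obtain representatives in $B_\Lambda(x)\cap\{\rho\ge c\}\subset X_i$, with $\Lambda$ and $c$ independent of $i$. They lie within distance $o(1)$ of a fixed compact subset of $T^*$. This subset is contained in a product $Q$ of a cube, an interval, and the surface $Y$ with small open disks around the points $\xi_j$ removed.

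\textbf{Step 2.} \emph{The meridian around each $\xi_j$ has trivial monodromy for large $i$.}

Let $y=(0,1,\xi_j)\in T$ and $y_i\to y$. Choose a chart $F$ from a small neighbourhood of $y$ onto $\R^{N-2}\times\R^2$, with $F(y)=0$, in which the complement of $T^*$ is the axis $\R^{N-2}\times\{0\}$. Fix $R$ such that $\bar B_{3R}(y)$ lies in the domain of $F$, and put $s:=\sigma R/5$. Choose $\tau>0$ so that the closure of
\[
P:=\{(w,w')\in\R^{N-2}\times\R^2:\ |w|<\tau,\ |w'|<\tau\}
\]
lies in $F(B_{s/2}(y))$. Let $P':=P\cap\{|w'|>\tau/2\}$. We now take the regular base point $q$ in $F^{-1}(P')$.

Every loop in $B_s(y_i)$ at $q_i$ is a product of loops of length at most $5s$. By Theorem~\ref{thm:paths}, these are homotopic in $B_R(q_i)$ to loops within distance $o(1)$ of a fixed compact set which misses the axis. Enlarge this set to a set $Q'$ which contains $F^{-1}(P')$ and which, in the chart, is the product of a cube and an annulus around the axis.

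Let $g_i$ be the monodromy of the generator of $\pi_1(Q',q)$. The monodromy of $\pi_1(B_s(y_i),q_i)$ lies in the cyclic group $\langle g_i\rangle$. It therefore defines a homomorphism
\begin{equation}\label{eq:monodromy}
H_1(B_s(y_i))\to\langle g_i\rangle .
\end{equation}

By Tietze's theorem there are continuous maps $F_i:\bar B_s(y_i)\to\R^N$ which converge uniformly to $F$. Let $W_i$ be the component of $F_i^{-1}(P)$ containing $q_i$, and let $W_i':=W_i\cap F_i^{-1}(P')$. For large $i$ we have $W_i\Subset B_s(y_i)$, and $F_i:W_i\to P$ is proper.

A loop $\gamma$ in $W_i'$ can be joined to $q_i$ within distance $o(1)$ of $F^{-1}(P')$. Hence \eqref{eq:monodromy} sends it to $g_i^{k}$, where $k$ is the winding number of $F_i\circ\gamma$ around the axis.

Generalized manifolds are locally orientable and satisfy Poincar\'e duality \cite{B97}. So $W_i$ is orientable for large $i$. We claim that $F_i:W_i\to P$ has degree $\pm1$. Let $B\subset P'$ be a small closed ball centred at $F(q)$. By Remark~\ref{rm:transfer} there are maps $\Psi_i:B\to W_i$ which converge uniformly to $F^{-1}$. Thus $F_i\circ\Psi_i$ has degree $1$ at $F(q)$.

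The set $F_i^{-1}(F(q))$ lies in a closed ball $K_i$ of radius $o(1)$ around $q_i$. This ball is connected and misses $\Psi_i(\partial B)$. The group $H_N(W_i,W_i\setminus K_i)$ is generated by the fundamental class, so $\Psi_i$ represents an integer multiple of that class. The degree of $F_i$ therefore divides $1$, as claimed.

By duality, a proper map of degree $\pm1$ induces a surjection $H_2(W_i,W_i')\to H_2(P,P')$. Take a preimage of the class of a disk normal to the axis. Its boundary is a class in $H_1(W_i')$ which has winding number $\pm1$ and vanishes in $H_1(B_s(y_i))$. By \eqref{eq:monodromy}, $g_i$ is trivial.

\textbf{Step 3.} By Step 2 and Remark~\ref{rm:transfer}, for large $i$ the surjection of Step 1 kills the boundary circles of the removed disks. So it factors through $\pi_1(Y)$, and $\Gamma_x$ is abelian. Since $\Gamma_x$ is also perfect, it is trivial.
\end{proof}

\section{Manifold recognition and stability}\label{sec:conclusion}

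\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $U$ is a manifold, it has dimension $N$, because $\cM$ is open and dense. Both conditions then hold. Conversely, assume that they hold. By \eqref{eq:nobdry}, $U$ is disjoint from $\partial X$, so it has the disjoint disks property by Theorem~\ref{thm:ddp}. Each component of $U$ meets $\cM$, and is a manifold by Theorem~\ref{thm:EQ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $\mathcal D\subset U$ be the set of points which are not $1$-LCC. By Theorem~\ref{thm:groups} it is countable and contained in $\cS^{N-4}$. At $x\in\mathcal D$ the group $\Gamma_x$ is nontrivial and perfect, so $60\le|\Gamma_x|\le1/\Theta(x)$. No point of $\overline{\mathcal D}$ is a manifold point, and $U\setminus\overline{\mathcal D}$ is a manifold by Theorem~\ref{thm:main}. This proves (i). The two sets in (ii) are open and disjoint from $\mathcal D$, so they are manifolds.

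For (iii), the product $X\times\R$ is a noncollapsed $\RCD$ space of dimension $N+1\ge5$, and $U\times\R$ is a generalized manifold. By Theorem~\ref{thm:main} it suffices to check that each point $(x,0)$ is $1$-LCC.

Given $R$, take $r\le R$ as in Theorem~\ref{thm:wang}. Let $(\alpha,\beta)$ be a loop in $B_r(x)\times(-r,r)$ which misses $(x,0)$. By \eqref{eq:avoid}, after a small homotopy we may assume that $\alpha$ misses $x$. Deform $\beta$ linearly to the constant $r/2$, and then contract $\alpha$ in $B_R(x)$. These homotopies avoid $(x,0)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stability}]
A finite dimensional limit of closed $N$-manifolds with a common contractibility function is a generalized $N$-manifold \cite{GPW90}. Moreover, there are homotopy equivalences $X_i\to X$ for which the tracks of the homotopies, measured in $X$, have diameters tending to zero \cite{P90}.

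By the theorem of Chapman and Ferry \cite{CF79}, a homotopy equivalence from a closed manifold to a fixed closed manifold of dimension at least five is homotopic to a homeomorphism once these tracks are small enough. By Theorem~\ref{thm:structure}(iii) this applies to $X_i\times S^1\to X\times S^1$. If $\Theta>1/60$ on $\cS^{N-4}(X)$, then $X$ is a manifold by Theorem~\ref{thm:structure}(i), and it applies to $X_i\to X$.
\end{proof}

\end{document}
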